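\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bD}{\mathbf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\opH}{\mathrm H}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
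\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[The second Frobenius kernel]{The cohomology of the second Frobenius kernel of a semisimple algebraic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple, simply connected algebraic group in characteristic $p>0$, with Frobenius kernels $G_r$. This paper determines the character of $\opH^n(G_2,k)$, for every root system and every degree $n$, once $p$ exceeds a bound depending only on the root system. The untwisted module $\opH^n(G_2,k)^{[-2]}$ is shown to have a good filtration. This proves Donkin's conjecture for the second Frobenius kernel, with trivial coefficients, in large characteristic. The multiplicities are equivariant Betti numbers of modules of covariants on the normalized isospectral commuting variety of the complex Lie algebra.

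The proof exhibits the $G_1$-cohomology of the polynomial functions on $\mathrm{Lie}\,G$ as a direct summand of an equivariant de Rham cohomology, which is then computed with the Cartier isomorphism.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a split semisimple, simply connected algebraic group over a field $k$ of characteristic $p>0$. Let $\g$ be its Lie algebra, $\cN\subset\g$ the nullcone, and $G_r$ the $r$th Frobenius kernel. When $p$ exceeds the Coxeter number $h$, work of Friedlander--Parshall \cite{FP} and Andersen--Jantzen \cite{AJ} identifies $\opH^\bullet(G_1,k)^{[-1]}$ with $k[\cN]$. In particular, this module has a good filtration, that is, a filtration whose sections are dual Weyl modules $\nabla(\lambda)$. Parshall and Scott \cite{PS} proved that, for large $p$, the modules $\Ext^n_{G_1}(L,L')^{[-1]}$ have good filtrations for all $p$-regular irreducible $L,L'$, and they computed the multiplicities. They also recall the general question behind their theorem. Donkin \cite{Don} had conjectured that $\opH^n(G_r,V)^{[-r]}$ has a good filtration, for every $r$, whenever $V$ has one. Van der Kallen \cite{vdK1} found modules $V$ for which this fails, but the basic case $V=k$ has remained open for $r\geq2$.

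Indeed, little is known about $\opH^\bullet(G_r,k)$ itself when $r\geq 2$. Suslin, Friedlander and Bendel \cite{SFB} described its spectrum up to homeomorphism. The cohomology groups have been computed in low degrees, for $SL_2$, and in a few other cases of small rank; see \cite{AJ}, \cite{KSTY}, \cite{vdK2}, \cite{Ngo} and \cite{BNP}. The present paper treats $r=2$, in all types and all degrees, for large $p$.

The answer involves a complex variety. Let $\ft$ be a Cartan subalgebra and $W$ the Weyl group. The isospectral commuting variety parametrizes pairs of commuting elements of $\g_\CC$, together with an ordering of their joint eigenvalues. Its normalization $\fX$ maps to $\ft_\CC\times\ft_\CC$, and $\CC[\fX]$ is a bigraded algebra with an action of $G_\CC\times W$. Let $A$ be its reduction mod $p$, and let $C=\bigoplus_eC_e$ be the coinvariant algebra of $W$. There are three main results.

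First, Theorem \ref{main} proves that $\opH^n(G_2,k)^{[-2]}$ has a filtration with sections
\[
\Hom_W\bigl(C_e,\ \Tor_i^{k[\ft\times\ft]}(A,k)^{a,b}\bigr),\qquad 2pa+2b-2e-i=n,
\]
where $(a,b)$ is the bidegree. Each section has a good filtration. Thus Donkin's conjecture holds for $r=2$, $V=k$ and large $p$. To our knowledge, this is the first calculation of the cohomology of a higher Frobenius kernel which is valid in all degrees and in arbitrary rank.

Second, Theorem \ref{mult} expresses the multiplicities in terms of characteristic zero data. For example, the total multiplicity of $\nabla(\lambda)$ in $\opH^\bullet(G_2,k)^{[-2]}$ is the sum of the Betti numbers of the module of covariants of type $\lambda$ on $\fX$. For $SL_n$, one of these modules is Haiman's ideal of the big diagonal, and the $q,t$-Catalan numbers appear in the cohomology of $G_2$; see Corollary \ref{catalan}.

Third, Theorem \ref{adjoint} computes $\opH^\bullet(G_1,k[\g])$. It vanishes in odd degrees, it is Cohen--Macaulay, and its untwist has a good filtration. The vanishing in degree $1$ is due to Tange \cite{Ta}, under much weaker assumptions on $p$.

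The third result is the main step. The group $G$ acts on a smooth scheme $Y$ over $\ft$, of relative dimension $\dim G$, and the infinitesimal action has as its determinant the product of the positive roots. It follows that the Lie algebra cochain complex of $k[\g]$ is a direct summand of the relative de Rham complex of $Y$. This summand can be followed through a version of equivariant de Rham cohomology adapted to $G_1$. The Cartier isomorphism then produces the Koszul complex of the commutator map on a Borel subalgebra, whose cohomology was found by Ginzburg \cite{Gi}.\footnote{The splitting is a relative of the description of the Harish-Chandra $\cD$-module by Hotta and Kashiwara \cite{HK}, and that module is used in \S4 to identify the summand. Coherent cohomology of a similar kind describes the Hochschild cohomology of the small quantum group \cite{BL}.} The other substantial results used are the formality theorem of Achar and Riche \cite{AR} and the decomposition theorem of Deligne and Illusie \cite{DI}.

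The Lusztig character formula is not needed. The bound on $p$ comes from reducing Ginzburg's theorem mod $p$, and it is not made explicit. We do not determine the ring structure of $\opH^\bullet(G_2,k)$, and we do not treat $r\geq3$.

\subsection{Notation}
\begin{enumerate}
\item The root system is fixed. The groups $G\supset B=TU$, with Lie algebras $\g\supset\fb=\ft\oplus\fn$, come from split group schemes over $\ZZ$. Put $N=\dim\fn$. Cohomology commutes with field extension, so from now on $k=\mathbb F_p$. The $r$th Frobenius twist of a $G$-module $V$ is $V^{[r]}$.

\item The prime $p$ is \emph{large} if it exceeds a bound depending only on the root system. We always assume that $p>h$, that $p>N$, that $p\nmid|W|$, and that the Killing form is nondegenerate.

\item Put $I=k[\ft]^W=k[\g]^G$ and $C=k[\ft]\otimes_Ik$. Let $\delta\in k[\ft]$ be the product of the positive roots, and let $\varepsilon=|W|^{-1}\sum_w\sgn(w)w$. Then $\partial=\delta^{-1}\varepsilon$ is an $I$-linear map $k[\ft]\to I$ with $\partial(\delta)=1$. For a $W$-module $M$, write $M^{\sgn}=\varepsilon M$. Recall that $C$ is the regular representation of $W$, and that $C_{N-e}\cong C_e^*\otimes\sgn$.

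\item Let $F$ be the Frobenius endomorphism of $k[\ft]$. For a $k[\ft]$-module $M$, put $F^*M=k[\ft]\otimes_{F,k[\ft]}M$. If $M$ is graded, then $\phi\otimes m$ has degree $\deg\phi+p\deg m$. If $M$ is $W$-equivariant, then $W$ acts diagonally on $F^*M$.

\item If $\sigma$ is a section of a vector bundle $\mathcal V$, then $\Kos(\sigma)$ is the complex $\Lambda^\bullet\mathcal V^*$, in degrees $\leq0$, with differential contraction by $\sigma$. Suppose that $\mathcal V_1\subset\mathcal V$ is a subbundle and that the image of $\sigma$ in $\mathcal V/\mathcal V_1$ is a regular section, with zero scheme $Z$. Then $\sigma|_Z$ is a section of $\mathcal V_1|_Z$, and restriction is a quasi-isomorphism
\begin{equation}\label{koszul}
\Kos(\sigma)\longrightarrow\Kos(\sigma|_Z).
\end{equation}
\end{enumerate}

\section{Varia}

This section states the known results that will be used, and draws two consequences from them.

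\subsection{Algebraic groups}
The class of $G$-modules with a good filtration is closed under extensions, direct summands, tensor products, and cokernels of injections. It contains $k[\g]$; see \cite[II.4]{Jan}. The algebra $k[\g]$ is free over $I$, and $k[\g]\otimes_Ik=k[\cN]$. We have $\opH^{2j}(G_1,k)\cong k[\cN]_j^{[1]}$, and the odd cohomology vanishes \cite[II.12]{Jan}.

The formality and induction theorems of Achar and Riche \cite{AR} give, for $p>h$, a degrading functor from the derived category of $G\times\mathbb G_m$-equivariant coherent sheaves on the Springer resolution $\widetilde\cN$ to the derived category of $G$-modules. It sends $V\otimes\cO$ to $V^{[1]}$. Since $R\Gamma(\widetilde\cN,\cO)=k[\cN]$, it gives
\begin{equation}\label{AR}
\Ext^n_G(V^{[1]},k)\cong\bigoplus_j\Ext_G^{n-2j}(V,k[\cN]_j)
\end{equation}
for every finite dimensional $G$-module $V$.

\begin{prop}\label{LHS}
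There is an isomorphism of $G$-modules
\[
\opH^n(G_2,k)^{[-2]}\cong\bigoplus_{s+2j=n}\opH^s(G_1,k[\cN]_j)^{[-1]}.
\]
\end{prop}

\begin{proof}
Comparing dimensions in (\ref{AR}) shows that the Hochschild--Serre spectral sequence for $\Ext^\bullet_G(V^{[1]},k)$, relative to $G_1$, degenerates. So its edge maps are surjective. Take $V=k[\cN]_j$. We obtain a morphism $k[\cN]_j^{[1]}[-2j]\to R\Gamma(G_1,k)$ in the derived category of $G/G_1$-modules which is an isomorphism on $\opH^{2j}$. The sum of these morphisms is an isomorphism. Now apply $R\Gamma(G_2/G_1,-)$.
\end{proof}

\subsection{Two schemes over $\ft$}\label{schemes}
Let $X=G\times^B\fb$, with its maps $f:X\to\g$ and $X\to\ft$. By \cite[Prop.~3.4.1]{BMR},
\begin{equation}\label{functions}
R\Gamma(X,\cO_X)=k[\ft]\otimes_Ik[\g].
\end{equation}
A superscript $\rs$ indicates the open set where $\delta\neq0$. The scheme $X^\rs=G/T\times\ft^\rs$ is affine, and $W$ acts on it over $\g$.

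Let $Y=X\times_{G/B}G/U$, a $T$-torsor over $X$. Both $X$ and $Y$ are smooth over $\ft$, and $G$ acts along the fibers. Let $\cT_X$ be the relative tangent bundle of $X/\ft$. Let $\cT_Y$ be the bundle on $X$ obtained from the relative tangent bundle of $Y/\ft$ by descent. At the point $[1,x]$ of $X$, there are exact sequences
\begin{equation}\label{tangent}
0\to\fn\to\cT_X\to\g/\fb\to0,\qquad 0\to\fn\oplus\ft\to\cT_Y\to\g/\fb\to0.
\end{equation}
Up to an overall sign, the vector field defined by $y\in\g$ has image $y+\fb$ in $\g/\fb$. If $y\in\fb$, its value is $[y,x]$ in $\cT_X$ and $([y,x],y+\fn)$ in $\cT_Y$.

\subsection{The isospectral commuting variety}
Over $\CC$, let $\fX$ be the normalization of the closure of the image of
\[
G/T\times\ft\times\ft\longrightarrow\g\times\g\times\ft\times\ft,\qquad (gT,h_1,h_2)\mapsto(gh_1,gh_2,h_1,h_2).
\]
Write $(x,y,h_1,h_2)$ for a point of the target. The variety $\fX$ has dimension $\dim\g+\dim\ft$, it is finite over $\g\times\g$, and $G\times W$ acts on it. Its coordinate ring is bigraded. Linear functions of $x,h_1$ have bidegree $(1,0)$, and linear functions of $y,h_2$ have bidegree $(0,1)$.

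Over any base ring, put $X_2=G\times^B(\fb\times\fb)$. The commutator $\fb\times\fb\to\fn$ defines a section $\kappa$ of a vector bundle of rank $N$ on $X_2$. Where $\delta(h_1)\neq0$, this section is regular, with zero scheme $G/T\times\ft^\rs\times\ft$.

\begin{thm}[Ginzburg {\cite[\S\S1.3, 1.6]{Gi}}]\label{ginzburg}
The variety $\fX$ is Cohen--Macaulay. Over $\CC$, the hypercohomology $\opH^i(X_2,\Kos(\kappa))$ vanishes for $i\neq0$, and it is $\CC[\fX]$ for $i=0$.
\end{thm}

Now work over $k$, and define
\[
A=\opH^0(X_2,\Kos(\kappa)),\qquad \bar A=A/(h_2),\qquad \sT_i=\Tor_i^{k[\ft\times\ft]}(A,k).
\]
Here $(h_2)$ is the ideal generated by the coordinates of $h_2$. These spaces are bigraded. We write $\sT_i^{a,b}$ for a bihomogeneous component, and $A_b$, $\bar A_b$ for the parts of second degree $b$. The latter are regarded as graded $k[\ft]$-modules by means of $h_1$ and the first degree.

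\begin{lem}\label{reduction}
If $p$ is large, the following statements hold.

(a) $\opH^i(X_2,\Kos(\kappa))=0$ for $i\neq0$.

(b) Restriction $A\to A^\rs:=k[G/T\times\ft^\rs\times\ft]$ is injective, and its image is $W$-stable.

(c) The coordinates of $h_2$ form a regular sequence on $A$, and $\bar A$ is a Cohen--Macaulay $k[\g\times\g]$-module of dimension $\dim\g$.

(d) The $G\times W$-module $\sT_i^{a,b}$ is a reduction mod $p$ of its complex analogue. The $k[\g\times\g]$-modules $\sT_i$ are generated in bidegrees $(a,b)$ with $b<p$.

(e) The $G$-modules $\bar A$ and $\sT_i$ have good filtrations.
\end{lem}

\begin{proof}
In characteristic zero, (a) and (b) follow from Theorem \ref{ginzburg}. The locus $h_2=0$ in $\fX$ is finite over the set of commuting pairs $(x,y)$ with $y$ nilpotent. There are finitely many nilpotent orbits, so this set has dimension $\dim\g$. Since $\fX$ is Cohen--Macaulay, (c) also holds in characteristic zero.

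Make the same definitions over $\mathscr Z=\ZZ[1/M]$. Since $X_2\to\g\times\g$ is proper, all the modules concerned are finitely generated over $\mathscr Z[\g\times\g]$. By generic freeness, we may enlarge $M$ so that any given finite set of such modules is free over $\mathscr Z$. The cohomology of a given bounded complex of such modules then commutes with reduction mod $p$. We may also arrange that $W$ preserves $A_{\mathscr Z}$. Apply this to $R\Gamma(X_2,\Kos(\kappa))$, to multiplication by $\delta(h_1)$ on $A_{\mathscr Z}$, and to the Koszul complexes of $A_{\mathscr Z}$ for $h_2$ and for $(h_1,h_2)$. This gives (a), (b), (d), and the first part of (c).

Over $\mathbb Q$, each of $\bar A$ and $\sT_i$ has a finite minimal equivariant free resolution, with terms $V_j\otimes\mathbb Q[\g\times\g]$. In each $V_j$ choose a lattice which is a direct sum of dual Weyl lattices. After $M$ is enlarged again, the resolutions are defined over $\mathscr Z$ and stay exact mod $p$. Their terms have good filtrations, which proves (e). The resolution of $\bar A$ has length $\dim\g$, and its Hilbert series is unchanged by reduction. This completes the proof of (c).
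\end{proof}

\subsection{De Rham complexes}\label{deRham}
Let $P$ be smooth over $\ft$, and let $\Omega_P$ be its relative de Rham complex. We regard $\Omega_P$ as a complex of modules on $P'=P\times_{\ft,F}\ft$ by means of the relative Frobenius. The Cartier isomorphism identifies the algebra of relative forms on $P'$ with the cohomology algebra $\mathcal H^\bullet(\Omega_P)$. It sends $d(\phi\otimes1)$ to the class of $\phi^{p-1}d\phi$. For a relative vector field $v$, there is Hochschild's identity
\begin{equation}\label{hochschild}
\phi^{p-1}v^p(\phi)-v^{p-1}\bigl(\phi^{p-1}v(\phi)\bigr)=v(\phi)^p.
\end{equation}
See \cite[\S7.1]{Ka}. If $P$ lifts to a smooth scheme over $\ft_{\ZZ/p^2}$, then so does $P'$. In that case, by \cite[Cor.~3.7]{DI}, the truncation $\tau_{<p}\Omega_P$ is the direct sum of its shifted cohomology sheaves in the derived category of $P'$.

\section{Equivariant de Rham cohomology}

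This section defines an equivariant de Rham cohomology for $G_1$, and computes it for $X$ and $Y$ in Corollary \ref{XY}.

Let $u$ be the restricted enveloping algebra of $\g$, with generators $L_\xi$, $\xi\in\g$. Let $\bu=u\ltimes\Lambda(\g)$, where the exterior generators $\iota_\xi$ have degree $-1$. With
\[
[L_\xi,\iota_\eta]=\iota_{[\xi,\eta]},\qquad d\iota_\xi=L_\xi,
\]
this is a finite dimensional dg Hopf algebra, whose generators are primitive. If $G$ acts on a smooth scheme $P$ over $\ft$, then $\bu$ acts on $\Omega_P$ by Lie derivatives and contractions. It acts in the same way on the Chevalley--Eilenberg complex $C^\bullet(\g,M)$ of a $G$-module $M$.

Let $\mathbf B$ be the bar resolution of $k$ over $\bu$. It lies in degrees $\leq0$, and it is finite dimensional in each degree. For a dg $\bu$-module $K$, or a sheaf of such modules, put
\[
\bE(K)=\Hom_\bu(\mathbf B,K).
\]
This functor preserves quasi-isomorphisms and $G$-equivariance, and $\bE(K)$ is a module over the dg algebra $\bE(k)$.

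\begin{lem}\label{dga}
(a) The algebra $\opH^\bullet(\bu)$ is the exterior algebra on $\opH^{-1}(\bu)\cong\g^{[1]}$. The class corresponding to $\xi$ is represented by $\theta_\xi=\iota_{\xi^{[p]}}-L_\xi^{p-1}\iota_\xi$.

(b) For a $G$-module $M$, the complex $\bE(C^\bullet(\g,M))$ computes $\opH^\bullet(G_1,M)$.
\end{lem}

\begin{proof}
(a) Define $\mathbf U$ in the same way as $\bu$, using the full enveloping algebra. It is the Chevalley--Eilenberg resolution of $k$. It is free over the central subalgebra $S(\g^{[1]})$ generated by the elements $z_\xi=L_{\xi^{[p]}}-L_\xi^p$, and $\bu=\mathbf U/(z_\xi)$. Adjoin to $\mathbf U$ exterior variables $\epsilon_\xi$ of degree $-1$, with $d\epsilon_\xi=z_\xi$. There are $G$-equivariant quasi-isomorphisms of dg algebras
\[
\bu\longleftarrow\mathbf U\otimes\Lambda(\g^{[1]})\longrightarrow\Lambda(\g^{[1]}).
\]
The cycle $\theta_\xi-\epsilon_\xi$ maps to $\theta_\xi$ on the left and to $-\epsilon_\xi$ on the right.

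(b) The projection $C^\bullet(\g,M)\to M$ induces an isomorphism $C^\bullet(\g,M)\cong\Hom_u(\bu,M)$. So $\bE(C^\bullet(\g,M))=\Hom_u(\mathbf B,M)$. Finally, $\mathbf B$ is a free resolution of $k$ over $u$.
\end{proof}

In particular, $\opH^\bullet(\bE(k))=S(\g^*)^{[1]}$, with generators in degree $2$.

Let $G$ act on a smooth scheme $P$ over $\ft$. The infinitesimal action is a section of the relative tangent bundle of $P$, pulled back to $P\times\g$. Its Koszul complex is the direct sum of the complexes
\[
\cC_b(P):\quad\Omega^b_P\to S^1(\g^*)\otimes\Omega_P^{b-1}\to\cdots\to S^b(\g^*)\otimes\cO_P,\qquad b\geq0,
\]
placed in degrees $-b,\dots,0$.

\begin{prop}\label{cartier}
The complex $\bE(\Omega_P)$ on $P'$ has an exhaustive filtration $0=\bE_{\leq-1}\subset\bE_{\leq0}\subset\bE_{\leq1}\subset\cdots$ with
\[
\gr_b\bE(\Omega_P)\simeq\cC_b(P')[-2b].
\]
These quasi-isomorphisms are natural in $P$ and compatible with the action of $S(\g^*)$. They are equivariant when $G$ acts on the right side through Frobenius.
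\end{prop}

\begin{proof}
Filter $\bu$ and $\Omega_P$ by their canonical truncations $\tau_{\leq i}$. These filtrations are compatible with the multiplication and the action. They induce a filtration of $\mathbf B$. Let $\bE_{\leq b}$ consist of the maps $\mathbf B\to\Omega_P$ which raise the filtration by at most $b$. Then $\gr\bE(\Omega_P)$ is the bar cochain complex of $\gr\bu$ with coefficients in $\gr\Omega_P$. The maps $\gr\bu\to\opH^\bullet(\bu)$ and $\gr\Omega_P\to\mathcal H^\bullet(\Omega_P)$ are compatible quasi-isomorphisms. Hence
\begin{equation}\label{gr}
\gr\bE(\Omega_P)\simeq R\Hom_{\Lambda(\g^{[1]})}\bigl(k,\mathcal H^\bullet(\Omega_P)\bigr).
\end{equation}

The class of $\theta_\xi$ is primitive, for reasons of degree. So it acts on $\mathcal H^\bullet(\Omega_P)$ by an $\cO_{P'}$-linear derivation. By (\ref{hochschild}), it sends $\phi^{p-1}d\phi$ to $(L_\xi\phi)^p$. Under the Cartier isomorphism, it is therefore contraction with the vector field of $\xi$ on $P'$. Compute (\ref{gr}) with the minimal resolution of $k$ over the exterior algebra. The result is $S(\g^*)\otimes\Omega^\bullet_{P'}$ with the Koszul differential. The term $S^j(\g^*)\otimes\Omega^i_{P'}$ has cohomological degree $2j+i$ and filtration degree $i+j$, as required.
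\end{proof}

From now on, $\Omega_Y$ denotes the complex of \emph{$T$-invariant} relative forms on $Y$. Thus $\Omega_Y=\Lambda^\bullet\cT_Y^*$ is a complex on $X$ which contains $\Omega_X$. Taking $T$-invariants is exact, so Proposition \ref{cartier} applies to it. For $P=X,X^\rs,Y$, let $\bH^\bullet(P)$ be the hypercohomology of $\bE(\Omega_P)$. This is a $k[\ft]$-module, with an additional grading given by scaling $\fb$.

\begin{cor}\label{XY}
Assume that $p$ is large. The three spaces $\bH^\bullet(P)$ vanish in odd degrees. After untwisting the action of $G$,
\[
\bH^{2b}(X)=F^*A_b,\qquad\bH^{2b}(X^\rs)=F^*A_b^\rs,\qquad\bH^{2b}(Y)=F^*\bar A_b.
\]
The second identification is $W$-equivariant. The natural map $\bH^\bullet(X)\to\bH^\bullet(X^\rs)$ is the evident injection, and the natural map $\bH^\bullet(X)\to\bH^\bullet(Y)$ is the evident surjection.
\end{cor}

\begin{proof}
Apply (\ref{koszul}) to the sequences (\ref{tangent}). The section $y+\fb$ on $X\times\g$ is regular, with zero scheme $X_2$. So $\bigoplus_b\cC_b(X)\simeq\Kos(\kappa)$. For $Y$, the result is $\Kos(\kappa)\otimes\Kos(h_2)$. By Lemma \ref{reduction}(a),(c), the hypercohomology of $\cC_b$ in the three cases is $A_b$, $A_b^\rs$ and $\bar A_b$, in degree $0$. Passing from $P$ to $P'$ applies the exact functor $F^*$. Thus $\gr_b\bE(\Omega_P)$ has hypercohomology only in degree $2b$. The corollary now follows from Proposition \ref{cartier} and Lemma \ref{reduction}(b).
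\end{proof}

\section{Functions on the Lie algebra}

The aim of this section is the following theorem. Lemma \ref{splitting} shows that $\opH^\bullet(G_1,k[\g])$ is a direct summand of $\bH^\bullet(Y)$, and Lemma \ref{idempotent} says which summand it is.

\begin{thm}\label{adjoint}
Assume that $p$ is large. Then $\opH^n(G_1,k[\g])=0$ for odd $n$, and
\[
\opH^{2b}(G_1,k[\g]_j)^{[-1]}\cong(F^*\bar A_b)^{\sgn}_{j+N}.
\]
These isomorphisms respect the actions of $G$, of $I$, of the $p$th powers in $k[\g]$, and of $S(\g^*)=\opH^\bullet(\bE(k))^{[-1]}$. In particular, $\opH^\bullet(G_1,k[\g])^{[-1]}$ has a good filtration, and it is a Cohen--Macaulay $k[\g\times\g]$-module of dimension $\dim\g$.
\end{thm}

The infinitesimal action is a map $\g\otimes\cO_X\to\cT_Y$ between bundles of the same rank. By \S\ref{schemes}, its determinant is $\delta$, up to a unit. The exterior powers of its transpose form a map of sheaves of dg $\bu$-modules
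\[
\beta:\Omega_Y\longrightarrow C^\bullet(\g,\cO_X),
\]
which is invertible on $X^\rs$. The matrix entries of $\alpha=\delta\beta^{-1}$ are, up to units, complementary minors. So $\alpha$ is defined on all of $X$. It commutes with the differential and with $\bu$, because it does so on the dense open set $X^\rs$. Both maps are $G$-equivariant and $k[\ft]$-linear.

Compute $R\Gamma(X,-)$ with the \v Cech complex of a finite affine cover. Using (\ref{functions}), define morphisms in the derived category of dg $I\otimes\bu$-modules:
\begin{equation}\label{zigzag}
\begin{aligned}
\mu:\ &C^\bullet(\g,k[\g])\xrightarrow{f^*}R\Gamma(C^\bullet(\g,\cO_X))\xrightarrow{\alpha}R\Gamma(\Omega_Y),\\
\pi:\ &R\Gamma(\Omega_Y)\xrightarrow{\beta}R\Gamma(C^\bullet(\g,\cO_X))\xleftarrow{\sim}k[\ft]\otimes_IC^\bullet(\g,k[\g])\xrightarrow{\partial}C^\bullet(\g,k[\g]).
\end{aligned}
\end{equation}

\begin{lem}\label{splitting}
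The composite $\pi\mu$ is the identity. Hence $R\Gamma(G_1,k[\g])$ is a direct summand of $R\Gamma(\bE(\Omega_Y))$ in the derived category of $I$-modules.
\end{lem}

\begin{proof}
We have $\beta\alpha=\delta$ and $\partial(\delta)=1$. For the second assertion, apply $\bE$ and use Lemma \ref{dga}(b).
\end{proof}

On $X^\rs$, the idempotent $\mu\pi$ becomes $\beta^{-1}\delta\partial\beta=\beta^{-1}\varepsilon\beta$. This does not yet determine its action on $\bH^\bullet(Y)$, which has $\delta$-torsion. The remedy is to lift the idempotent to $\bH^\bullet(X)$, which has none.

\begin{lem}\label{idempotent}
If $p$ is large, then $\mu\pi$ acts on $\bH^\bullet(Y)=F^*\bar A$ as $\varepsilon$.
\end{lem}

\begin{proof}
Let $\cD$ be the Weyl algebra of the vector space $\g$, generated by $k[\g]$ and the constant vector fields, without divided powers. Let $v_\xi\in\cD$ be the adjoint vector field of $\xi$. The sheaf $f^*\cD=\cO_X\otimes_{k[\g]}\cD$ has a flat connection which commutes with right multiplication by $\cD$. Put
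\[
K_X=R\Gamma(X,\Omega_X\otimes f^*\cD),\qquad K_Y=R\Gamma(X,\Omega_Y\otimes f^*\cD).
\]
Define $K_X^\rs$ and $K_Y^\rs$ in the same way, with $X^\rs$ in place of $X$.

\medskip\noindent\emph{Step 1: the module structure.}
Each of these complexes carries a right action $R$ of $\cD$, contractions $\iota_\xi$, and the operators $L_\xi$ obtained by differentiating the action of $G$. Cartan's formula now reads $[d,\iota_\xi]=L_\xi+R(v_\xi)$. Thus the complexes are dg modules over
\[
\bD=u\ltimes\bigl(\cD^{\mathrm{op}}\otimes\Lambda(\g)\bigr),\qquad d\iota_\xi=L_\xi+R(v_\xi).
\]
The differential is well defined because $L_\xi+R(v_\xi)$ commutes with $\cD^{\mathrm{op}}$. Since $\bD$ lies in degrees $\leq0$, its derived category has the usual truncation functors.

If $K$ is a dg $\bD$-module, then $K\otimes_\cD k[\g]$ is a dg $\bu$-module, with $u$ acting diagonally. Let $\Psi$ be the left derived functor of this construction. Since $\bD$ is a bounded complex of free $\cD^{\mathrm{op}}$-modules, the complex underlying $\Psi(K)$ is $K\otimes^L_\cD k[\g]$. Modules of the form $M\otimes_{k[\g]}\cD$ are acyclic for this tensor product. So the ordinary tensor product computes $\Psi$ on bounded complexes of such modules. In particular, $\Psi(K_X)=R\Gamma(\Omega_X)$, and similarly for the other three complexes.

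All the maps in (\ref{zigzag}) make sense with coefficients $\cD$ and $f^*\cD$ in place of $k[\g]$ and $\cO_X$. Here the Chevalley--Eilenberg differential is formed with the action of $\g$ given by the connection. The maps are $\bD$-linear. They define an endomorphism $e_Y$ of $K_Y$, in the derived category of $\bD$, with $\Psi(e_Y)=\mu\pi$.

\medskip\noindent\emph{Step 2: truncation.}
We claim that $K_X$ and $K_X^\rs$ have cohomology only in degree $2N$. Filter $\Omega_X\otimes f^*\cD$ by the subcomplexes with terms $\Omega_X^i\otimes f^*\cD_{\leq m+i}$, using the order filtration. This filtration is exhaustive and bounded below. The associated graded complex is $\Omega_X^\bullet\otimes k[\g^*]$. Its differential is exterior multiplication by the section $\sigma(z,\eta)=\eta\circ df_z$ of $\cT_X^*$ on $X\times\g^*$. The line bundle $\Omega_X^{2N}$ is trivial by (\ref{tangent}), so this complex is $\Kos(\sigma)[-2N]$.

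Identify $\g^*$ with $\g$ by the Killing form. The image of $\sigma$ in $\fn^*$ is regular, with zero scheme $X_2$. On $X_2$, the section $\sigma$ takes values in $(\g/\fb)^*=\fn$, and it equals $\pm\kappa$. The claim follows from (\ref{koszul}) and Lemma \ref{reduction}(a).

Next, filter $\Omega_Y$ by the kernels of the $(i+1)$-fold contractions with the vector fields of $T$. On invariant forms, these contractions anticommute with $d$. The sections of the resulting filtration of $K_Y$ are $K_X\otimes\Lambda^i(\ft^*)[-i]$, for $i\geq0$. The same holds over $X^\rs$. Therefore
\[
K_X\cong\tau_{\leq2N}K_Y,\qquad K_X^\rs\cong\tau_{\leq2N}K_Y^\rs.
\]
Put $e_X=\tau_{\leq2N}(e_Y)$. The map $K_X\to K_Y$ intertwines $e_X$ and $e_Y$.

\medskip\noindent\emph{Step 3: restriction to $X^\rs$.}
The group $W$ acts on $K_X^\rs$. It also acts on $K_Y^\rs$, by transport through the isomorphism $\beta$. The map $K_X^\rs\to K_Y^\rs$ is $W$-equivariant, because the actions of $G$ and $W$ on $X^\rs$ commute. Since $\delta\partial=\varepsilon$, restriction $K_Y\to K_Y^\rs$ intertwines $e_Y$ and $\varepsilon$. By truncation, $K_X\to K_X^\rs$ intertwines $e_X$ and $\varepsilon$.

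Now apply $\bE\circ\Psi$, take cohomology, and use Corollary \ref{XY}. The injection $F^*A\to F^*A^\rs$ shows that $e_X$ acts on $F^*A$ as $\varepsilon$. The surjection $F^*A\to F^*\bar A$ then shows that $e_Y$ acts on $F^*\bar A$ as $\varepsilon$.
\end{proof}

\medskip\noindent\underline{Proof of Theorem \ref{adjoint}.}
By the two lemmas and Corollary \ref{XY}, $\mu$ induces an isomorphism of $\opH^\bullet(G_1,k[\g])^{[-1]}$ with $(F^*\bar A)^{\sgn}$. It commutes with the stated actions. It raises the polynomial degree by $\deg\delta=N$. As a $G$-equivariant $k[\g\times\g]$-module, $F^*\bar A$ is a direct sum of $p^{\dim\ft}$ copies of $\bar A$. So the last assertion follows from Lemma \ref{reduction}(c),(e). \qed

\section{Filtrations}

This section passes from $k[\g]$ to $k[\cN]$, and then proves the main theorem. A spectral sequence has to be shown to degenerate. The formality statement needed for this is proved in \S\ref{appendix} (Appendix).

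\begin{prop}\label{nullcone}
Assume that $p$ is large. Then $\opH^s(G_1,k[\cN]_j)=0$ unless $j=pa-e$, with $a\geq0$ and $0\leq e\leq N$. In that case, $\opH^s(G_1,k[\cN]_j)^{[-1]}$ has a filtration by $G$-submodules with sections
\[
\Hom_W(C_e,\sT_i^{a,b}),\qquad 2b-i=s.
\]
\end{prop}

\begin{proof}
Since $k[\g]$ is free over the polynomial ring $I$, we have $R\Gamma(G_1,k[\cN])=R\Gamma(G_1,k[\g])\otimes^L_Ik$. This gives a spectral sequence
\begin{equation}\label{ss}
E_2^{-i,q}=\Tor_i^I\bigl(\opH^q(G_1,k[\g]),k\bigr)\Longrightarrow\opH^{q-i}(G_1,k[\cN]),
\end{equation}
with $0\leq i\leq\dim\ft$. It respects the polynomial grading and the actions of $G$ and $S(\g^*)$.

To compute $E_2$, note that $k[\ft]$ is flat over $I$ and that $F$ is flat. Also, $F(\ft^*)$ acts as zero on $C$, because $p>N$. Thus there are $W$-equivariant isomorphisms
\[
F^*\bar A\otimes_I^Lk\cong F^*\bar A\otimes^L_{k[\ft]}C\cong C\otimes_k\bigl(\bar A\otimes^L_{k[\ft]}k\bigr).
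\]
By Lemma \ref{reduction}(c), $\Tor_i^{k[\ft]}(\bar A,k)=\sT_i$. So Theorem \ref{adjoint} gives
\[
(E_2^{-i,2b})^{[-1]}\cong\bigoplus_{a,e}(C_{N-e}\otimes\sT_i^{a,b})^{\sgn}\cong\bigoplus_{a,e}\Hom_W(C_e,\sT_i^{a,b}),
\]
and the odd rows vanish. The summand indexed by $a,e$ has polynomial degree $j$, where $j+N=(N-e)+pa$.

It remains to prove that (\ref{ss}) degenerates. Let $b<p$. By Proposition \ref{formality} and Lemma \ref{splitting}, there is a morphism
\[
\opH^{2b}(G_1,k[\g])[-2b]\longrightarrow R\Gamma(G_1,k[\g])
\]
in the derived category of $I$-modules which is the identity on $\opH^{2b}$. Hence the row $q=2b$ consists of permanent cycles. By Lemma \ref{reduction}(d), these rows generate $E_2$ over $S(\g^*)$. The differentials are $S(\g^*)$-linear, so all of them vanish.
\end{proof}

\begin{thm}\label{main}
Assume that $p$ is large, and let $n\geq0$.

(a) The $G$-module $\opH^n(G_2,k)^{[-2]}$ has a filtration with one section $\Hom_W(C_e,\sT_i^{a,b})$ for each quadruple $(a,b,e,i)$ of nonnegative integers such that
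\[
2pa+2b-2e-i=n.
\]

(b) The $G$-module $\opH^n(G_2,k)^{[-2]}$ has a good filtration.
\end{thm}

\begin{proof}
Part (a) follows from Propositions \ref{LHS} and \ref{nullcone}, with $j=pa-e$ and $s=2b-i$. Since $p\nmid|W|$, each section is a direct summand of a sum of copies of $\sT_i^{a,b}$. It has a good filtration by Lemma \ref{reduction}(e). This proves (b).
\end{proof}

\section{Calculations}

In this section, $p$ is large. The multiplicities in Theorem \ref{main} are expressed in terms of $\fX$, and some of them are worked out.

For a dominant weight $\lambda$, let $V_\lambda$ be the irreducible $G_\CC$-module of highest weight $\lambda$, and put
\[
M_\lambda=\Hom_{G_\CC}(V_\lambda,\CC[\fX]).
\]
The embedding $\CC[\fX]\subset\CC[G/T\times\ft\times\ft]$ shows that $\CC[\fX]^G=\CC[\ft\times\ft]$. So $M_\lambda$ is a finitely generated, bigraded, $W$-equivariant module over $\CC[\ft\times\ft]$. Below, $\Tor$ is taken over this ring, and $C$ is the complex coinvariant algebra. Define
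\[
P_\lambda(z)=\sum_{n\geq0}\bigl[\opH^n(G_2,k)^{[-2]}:\nabla(\lambda)\bigr]z^n,
\]
where the brackets denote multiplicity in a good filtration.

\begin{thm}\label{mult}
For every dominant weight $\lambda$,
\[
P_\lambda(z)=\sum_{a,b,e,i}\dim\Hom_W\bigl(C_e,\Tor_i(M_\lambda,\CC)^{a,b}\bigr)\,z^{2pa+2b-2e-i}.
\]
In particular, $P_\lambda(1)$ is the sum of the Betti numbers of $M_\lambda$, and it does not depend on $p$.
\end{thm}

\begin{proof}
The multiplicities in a good filtration are determined by the character. So the formula follows from Theorem \ref{main} and Lemma \ref{reduction}(d). The second assertion holds because $C$ is the regular representation of $W$.
\end{proof}

Note that the bound on $p$ does not depend on $\lambda$.

For $G=SL_n$, let $J\subset\CC[\ft\times\ft]$ be the ideal generated by the alternating polynomials. Haiman proved that $J$ is the ideal of the union of the subspaces $\ker\gamma\times\ker\gamma$, where $\gamma$ runs over the roots \cite[Cor.~3.8.3]{H1}. He also proved that the Hilbert series of $\Tor_0(J,\CC)$ is the $q,t$-Catalan number $\mathrm{Cat}_n(q,t)$ \cite{H2}.

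\begin{cor}\label{catalan}
Let $G=SL_n$. Then $M_{n\varpi_1}\cong J\otimes\sgn$. The terms with $i=0$ in $P_{n\varpi_1}(z)$ have sum $\mathrm{Cat}_n(z^{2p},z^2)$.
\end{cor}

\begin{proof}
An element of $M_{n\varpi_1}$ is an invariant function on $\fX\times\CC^n$ of degree $n$ in $v\in\CC^n$. It is determined by its pullback to $\{T\}\times\ft\times\ft\times\CC^n$. This pullback is $T$-invariant, so it has the form $\phi(h_1,h_2)v_1\cdots v_n$.

Suppose that a root $\gamma$ vanishes on $h_1$ and $h_2$. The corresponding subgroup $SL_2$ is connected and acts on a finite fiber of the normalization map, so it fixes the image of $(T,h_1,h_2)$ in $\fX$. It does not fix $v_1\cdots v_n$. Hence $\phi(h_1,h_2)=0$, and so $\phi\in J$.

Conversely, the functions $\det(x^{a_1}y^{b_1}v,\dots,x^{a_n}y^{b_n}v)$ give a spanning set of the alternating polynomials. They come from $\g\times\g\times\CC^n$, so they are $W$-invariant. Thus $M_{n\varpi_1}\cong J\otimes\sgn$, and $W$ acts trivially on its space of generators. Only $e=0$ contributes when $i=0$.
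\end{proof}

\begin{rems}
(a) Let $G=SL_2$. Then $\CC[\fX]$ is the Segre product of $\CC[h_1,h_2]$ with the homogeneous coordinate ring of the quadric completion of $G/T$. So $M_{2m}=(h_1,h_2)^m$, with $W$-invariant generators. Its $m$ linear syzygies transform by $\sgn$. Hence
\[
P_{2m}(z)=\sum_{a=0}^mz^{2pa+2(m-a)}+\sum_{a=1}^mz^{2pa+2(m-a)-1}.
\]
This agrees with the calculation by induction from $B$; see \cite{AJ} and \cite{Ngo}.

(b) Let $G=SL_3$. Then $J$ is the ideal of three skew lines on a smooth quadric in $\mathbb P^3$. The module $M_{3\varpi_1}$ has generators in bidegrees $(1,1)$, $(0,3)$, $(1,2)$, $(2,1)$, $(3,0)$. Its first syzygies form one copy of the reflection representation in each of the bidegrees $(1,3)$, $(2,2)$, $(3,1)$. Its second syzygies form one copy of $\sgn$ in each of the bidegrees $(2,3)$, $(3,2)$. Therefore
\begin{align*}
P_{3\varpi_1}(z)={}&z^6+z^{2p+2}+z^{2p+4}+z^{4p+2}+z^{6p}\\
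&+(z+z^3)(z^{2p}+z^{4p-2}+z^{6p-4})+z^{4p-2}+z^{6p-4}.
\end{align*}
\end{rems}

\section{Appendix: formality in low degrees}\label{appendix}

This appendix proves the result quoted in Proposition \ref{nullcone}. It uses only \S\S2,3. We reduce to the theorem of Deligne and Illusie by approximating the action of $G$ with a free action, as in \cite{To}.

\begin{prop}\label{formality}
Assume that $p$ is large, and let $b<p$. In the derived category of $k[\ft]$-modules, there is a morphism $\bH^{2b}(Y)[-2b]\to R\Gamma(\bE(\Omega_Y))$ which is the identity in degree $2b$.
\end{prop}

\begin{proof}
By the proof of Corollary \ref{XY}, it suffices to find a section of
\begin{equation}\label{section}
R\Gamma(\bE_{\leq b}(\Omega_Y))\longrightarrow R\Gamma(\gr_b\bE(\Omega_Y))=\bH^{2b}(Y)[-2b].
\end{equation}
Both sides have cohomology only in degrees $\leq2b$.

Embed $G$ in $GL_m$ over $\ZZ$. Let $V$ be the space of $m\times m'$ matrices, and let $V^\circ$ be the open set of matrices of rank $m$. Choose $m'$ so that the complement has codimension $c>2p+2$. Put $P=Y\times V^\circ$. Then $P$ is a $G$-torsor over $Z=(\fb\times V^\circ)/U$. The scheme $Z$ is smooth over $\ft$, and it lifts to $\ZZ/p^2$.

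Let $\rho:P'\to Z'$ be the induced flat map. Pulling back forms gives a map $\rho^*\Omega_Z\to\Omega_P$, whose image is killed by all $L_\xi$ and $\iota_\xi$. So it defines a map $\rho^*\Omega_Z\to\bE(\Omega_P)$, which carries $\tau_{\leq b}$ into $\bE_{\leq b}$. On $\gr_b$, this is the inclusion
\[
\rho^*\Omega^b_{Z'}[-b]\longrightarrow\cC_b(P')[-2b].
\]
The inclusion is a quasi-isomorphism, since the sequence
\[
0\to\rho^*\Omega^1_{Z'}\to\Omega^1_{P'}\to\g^*\otimes\cO_{P'}\to0
\]
is exact. By \S\ref{deRham}, the map $\tau_{\leq b}\Omega_Z\to\Omega^b_{Z'}[-b]$ has a section. Hence so does
\begin{equation}\label{sectionP}
R\Gamma(\bE_{\leq b}(\Omega_P))\longrightarrow R\Gamma(\gr_b\bE(\Omega_P)).
\end{equation}

The torus $T\times\mathbb G_m$ acts on $P$ over $\ft$, through the torsor $Y\to X$ and by scaling $V$. It commutes with $G$. The weight zero part of (\ref{sectionP}) is a direct summand of that morphism, so it also has a section.

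Finally, pullback along $P\to Y$ maps (\ref{section}) to this weight zero part. We have $\opH^s(V^\circ,\Omega^i_V)=\opH^s(V,\Omega^i_V)$ for $s<c-1$, and the only forms of weight zero on $V$ are the constants. By Proposition \ref{cartier} and the K\"unneth formula, the cone of the pullback map on each $\gr_{b'}$ has cohomology only in degrees $\geq c-1$. The same is then true on $\bE_{\leq b}$. So (\ref{section}) is obtained from the weight zero part of (\ref{sectionP}) by applying $\tau_{\leq2p}$. It therefore has a section.
\end{proof}

\begin{thebibliography}{KSTY}

\bibitem[AR]{AR} P. Achar and S. Riche, Reductive groups, the loop Grassmannian, and the Springer resolution, \emph{Invent. Math.} 214 (2018), 289--436.

\bibitem[AJ]{AJ} H. H. Andersen and J. C. Jantzen, Cohomology of induced representations for algebraic groups, \emph{Math. Ann.} 269 (1984), 487--525.

\bibitem[BNP]{BNP} C. Bendel, D. Nakano and C. Pillen, Third cohomology for Frobenius kernels and related structures, \emph{Proc. Sympos. Pure Math.} 92 (2016).

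\bibitem[BL]{BL} R. Bezrukavnikov and A. Lachowska, The small quantum group and the Springer resolution, \emph{Contemp. Math.} 433 (2007), 89--101.

\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c and D. Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, \emph{Ann. of Math.} 167 (2008), 945--991.

\bibitem[DI]{DI} P. Deligne and L. Illusie, Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, \emph{Invent. Math.} 89 (1987), 247--270.

\bibitem[Don]{Don} S. Donkin, Good filtrations of rational modules for reductive groups, \emph{Proc. Sympos. Pure Math.} 47, Part 1 (1987), 69--80.

\bibitem[FP]{FP} E. Friedlander and B. Parshall, Cohomology of Lie algebras and algebraic groups, \emph{Amer. J. Math.} 108 (1986), 235--253.

\bibitem[Gi]{Gi} V. Ginzburg, Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs, \emph{Duke Math. J.} 161 (2012), 2023--2111.

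\bibitem[H1]{H1} M. Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture, \emph{J. Amer. Math. Soc.} 14 (2001), 941--1006.

\bibitem[H2]{H2} M. Haiman, Vanishing theorems and character formulas for the Hilbert scheme of points in the plane, \emph{Invent. Math.} 149 (2002), 371--407.

\bibitem[HK]{HK} R. Hotta and M. Kashiwara, The invariant holonomic system on a semisimple Lie algebra, \emph{Invent. Math.} 75 (1984), 327--358.

\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KSTY]{KSTY} M. Kaneda, N. Shimada, M. Tezuka and N. Yagita, Cohomology of infinitesimal algebraic groups, \emph{Math. Z.} 205 (1990), 61--95.

\bibitem[Ka]{Ka} N. Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), \emph{Invent. Math.} 18 (1972), 1--118.

\bibitem[Ngo]{Ngo} N. Ngo, Cohomology for Frobenius kernels of $SL_2$, \emph{J. Algebra} 396 (2013), 39--60.

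\bibitem[PS]{PS} B. Parshall and L. Scott, New graded methods in the homological algebra of semisimple algebraic groups, arXiv:1304.1461.

\bibitem[SFB]{SFB} A. Suslin, E. Friedlander and C. Bendel, Support varieties for infinitesimal group schemes, \emph{J. Amer. Math. Soc.} 10 (1997), 729--759.

\bibitem[Ta]{Ta} R. Tange, On the first restricted cohomology of a reductive Lie algebra and its Borel subalgebras, \emph{Ann. Inst. Fourier} 69 (2019).

\bibitem[To]{To} B. Totaro, Hodge theory of classifying stacks, \emph{Duke Math. J.} 167 (2018), 1573--1621.

\bibitem[vdK1]{vdK1} W. van der Kallen, Infinitesimal fixed points in modules with good filtration, \emph{Math. Z.} 212 (1993), 157--159.

\bibitem[vdK2]{vdK2} W. van der Kallen, Cohomology with Grosshans graded coefficients, \emph{CRM Proc. Lecture Notes} 35 (2004), 127--138.

\end{thebibliography}
\end{document}
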